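\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\et}{\quad\mbox{and}\quad}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\vol}{\operatorname{covol}}

\begin{document}

\title{On Wirsing's conjecture in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Every irrational real number $\xi$ lies within $q^{-2}$ of infinitely many
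fractions $p/q$. In 1961, E.~Wirsing \cite{Wi} asked whether this extends to
approximation in any degree $n$. The expected answer, known as Wirsing's
conjecture, is that for each transcendental real number $\xi$ and each
$\epsilon>0$ the inequality
\begin{equation}
 \label{eq:W}
 |\xi-\alpha|\le H(\alpha)^{-n-1+\epsilon}
\end{equation}
has infinitely many algebraic solutions $\alpha$ of degree at most $n$, where
$H(\alpha)$ is the naive height. H.~Davenport and W.~M.~Schmidt \cite{DSa}
proved this for $n=2$. In general, Wirsing obtained an exponent of about $n/2$
in place of $n+1$. Badziahin and Schleischitz \cite{BS} raised the factor
$1/2$ to $1/\sqrt3$, and Po\"els \cite{Pa} raised it to
$1/(2-\log2)\simeq0.765$. The same question can be asked for algebraic
integers of degree $n+1$. There, Davenport and Schmidt \cite{DS} reached an
exponent of about $n/2$, to which Po\"els and Roy \cite{PR} added a multiple
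of $\sqrt n$.

Both questions are tied to uniform approximation. Following \cite{BL}, let
$\hw_n(\xi)$ be the supremum of all $w$ such that, for every large $X$, some
non-zero integer polynomial $P$ of degree at most $n$ and height at most $X$
satisfies $|P(\xi)|\le X^{-w}$. The box principle gives $\hw_n(\xi)\ge n$.
When equality holds, the method of \cite{DS} answers both questions positively
for this $\xi$ and this $n$. Equality may fail, however. The extremal numbers
of D.~Roy \cite{Ra}, whose continued fractions are studied in \cite{Rc}, have
$\hw_2(\xi)=(3+\sqrt5)/2$, and some of them refute the expected exponent for
cubic integers \cite{Rb}. Moshchevitin \cite{Mo} has recently shown that
Dirichlet's exponent can also be uniformly exceeded on the graph of any
rational polynomial of degree at least three. For large $n$, Po\"els \cite{Pb}
proved that $\hw_n(\xi)\le2n-n^{1/3}/3+\cO(1)$.

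One is thus led to ask how many numbers can behave like the extremal ones. By
a theorem of Sprind\v zuk \cite{Sp}, they form a set of Lebesgue measure zero.
The problem of bounding the Hausdorff dimension of the exceptions to Wirsing's
conjecture is discussed by Khalil \cite{Kh}. Here we prove that, outside a set
of Hausdorff dimension zero, every real number satisfies $\hw_n(\xi)=n$ for
all but finitely many $n$. For such a number, Wirsing's conjecture and its
analogue for algebraic integers therefore hold, with the exact conjectured
exponent, in every sufficiently large degree. The result is unconditional.

\section{Notation and statements of the main results}

We write $\dim_H$ for Hausdorff dimension. Our two main results are the
following.

\begin{theorem}
 \label{thmA}
The set of real numbers $\xi$ such that $\hw_n(\xi)>n$ for infinitely many $n$
has Hausdorff dimension zero.
\end{theorem}

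\begin{theorem}
 \label{thmB}
For each real number $\xi$ outside a set of Hausdorff dimension zero, there is
an integer $n_0(\xi)$ with the following property. For every $n\ge n_0(\xi)$
and every $\epsilon>0$, the inequality \eqref{eq:W} has infinitely many
solutions in real algebraic numbers of degree $n$, and infinitely many
solutions in real algebraic integers of degree $n+1$.
\end{theorem}

They are proved in \S\ref{sec:A} and \S\ref{sec:B}. The difficulty is that the
excess $\hw_n(\xi)-n$ may tend to zero arbitrarily fast. We deal separately
with small and with large deviations from Dirichlet's theorem, which we
measure as follows.

Let $E_d$ be the space of polynomials of $\bR[T]$ of degree less than $d$, and
let $\|P\|$ be the largest absolute value of the coefficients of $P$. For
$\xi\in[0,1]$ and $a\ge b\ge0$, define a Euclidean norm $N=N_{\xi,a,b}$ by
\[
 N(P)^2=e^{2a}P(\xi)^2+e^{2b}P'(\xi)^2
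        +\sum_{i\ge2}\big(P^{(i)}(\xi)/i!\big)^2 .
\]
On $E_d$, with implied constants depending only on $d$, we have
\[
 N(P)\asymp\max\{e^a|P(\xi)|,\,e^b|P'(\xi)|,\,\|P\|\}
 \et N(TP)\ll N(P).
\]
A subspace $W$ of $E_d$ is \emph{rational} if it is spanned by
$W\cap\bZ[T]$. We then denote by $D(W)$ the covolume of this lattice for $N$,
and by $H(W)$ its covolume for the standard Euclidean norm. Thus
$1\le H(W)\ll D(W)$, $D(0)=1$, and $D(E_d)=e^{a+b}$ if $d\ge2$. For either
norm, the lattices $\Lambda,\Lambda'$ of integer points of two rational
subspaces satisfy
\begin{equation}
 \label{eq:sub}
 \vol(\Lambda+\Lambda')\vol(\Lambda\cap\Lambda')
 \le\vol(\Lambda)\vol(\Lambda'),
\end{equation}
as one sees by projecting orthogonally to $\Lambda\cap\Lambda'$.

\begin{definition}
For a rational subspace $W$ of $E_d$ with $\kappa=\dim(W)/d\in(0,1)$, put
\[
 \psi_d(W;\xi,a,b)=\frac{\kappa(a+b)-\log D(W)}{\kappa(1-\kappa)} .
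\]
For $R\ge1$ and $R\le s\le2R$, let $\Psi_d(\xi,R,s)$ be the maximum of
$\psi_d(W;\xi,s+b,b)$ over all such $W$ and all $b\in[0,2R-s]$. Let
$\Psi_d^-(\xi,R)$ and $\Psi_d^+(\xi,R)$ be the infimum and the supremum of
$\Psi_d(\xi,R,s)/R$ for $s\in[R,2R]$.
\end{definition}

The maximum exists because only finitely many $W$ have $H(W)$ below a given
bound.

\begin{definition}
A set $Y\subset\bR$ is \emph{$M$-thin} on $[s,s']$ if its intersection with
any interval of length $e^{-s}$ can be covered by $M$ intervals of length
$e^{-s'}$.
\end{definition}

Such a set is also $M$-thin on each subinterval of $[s,s']$. The next result,
proved in \S\ref{sec:C}, says that a small but persistent deviation forces
thinness on a well distributed set of scales. We write $|G|$ for the Lebesgue
measure of $G\subset\bR$.

\begin{theorem}
 \label{thmC}
Let $\epsilon,\delta>0$, and let $d\ge2$ and
$q\ge\max\{1/\delta,\,2d^3/\epsilon\}$ be integers. There is a constant $M$
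such that, for each large $R$, the set of all $\xi\in[0,1]$ with
\[
 \Psi_d^-(\xi,R)\ge\epsilon \et \Psi_d^+(\xi,R)\le\delta
\]
is a union of at most $(R+1)^q$ sets $Y$ with the following property. There
are $q$ subintervals of $[R,2R]$, on each of which $Y$ is $M$-thin, whose
union $G$ satisfies $|G\cap I|\ge|I|/5-\delta R$ for every interval
$I\subset[R,2R]$.
\end{theorem}

The last result, proved in \S\ref{sec:D}, says that large deviations rarely
occur in many degrees at the same scale.

\begin{theorem}
 \label{thmD}
Let $\gamma,\delta\in(0,1]$. Every infinite set $\cD$ of integers $d\ge2$
contains a finite non-empty subset $\cF$ such that the set of all
$\xi\in[0,1]$ satisfying
\begin{equation}
 \label{eq:large}
 \min_{d\in\cF}\Psi_d^+(\xi,R)>\delta
\end{equation}
for infinitely many integers $R\ge1$ has Hausdorff dimension at most $\gamma$.
\end{theorem}

Several known ideas enter the proofs. The function $\Psi_d$ is a variant of
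the height functions of Eskin, Margulis and Mozes \cite{EMM}. Such functions
were applied to singular systems of linear forms in \cite{KKLM} and to curves
in \cite{Kh}. The parameter $b$ plays the part of the centralizer of the copy
of $\mathrm{SL}_2$ tangent to the curve, which appears in the work of Shah
\cite{Sh}. Our use of \eqref{eq:sub} is the usual uniqueness argument for the
canonical filtration of a lattice \cite{Gr}. The proof of Theorem \ref{thmD}
uses an auxiliary polynomial attached to a short interval, as in the
determinant method of Bombieri and Pila \cite{BP}, and an auxiliary prime, as
in that of Heath-Brown \cite{HB}. Its zero estimate is in the spirit of Roth's
lemma \cite{Rt}, except that the dimensions of the blocks of variables
increase rapidly together with their degrees.

Throughout, implied constants may depend on the degrees and on the other
parameters that have been fixed. They do not depend on $\xi$, $R$, $a$, $b$,
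nor on the polynomials and subspaces under consideration.

\section{Proof of Theorem \ref{thmA}}
 \label{sec:A}

We deduce the result from Theorems \ref{thmC} and \ref{thmD}, starting with a
simple observation.

\begin{lemma}
 \label{A:lemma}
Let $\xi\in[0,1]$ and $d\ge2$. If $\hw_{d-1}(\xi)>d-1$, there is a rational
$\epsilon_d>0$ such that $\Psi_d^-(\xi,R)\ge\epsilon_d$ for all large $R$.
\end{lemma}

\begin{proof}
Choose $w$ with $d-1<w<\hw_{d-1}(\xi)$. For each large $s$, the definition of
$\hw_{d-1}$, applied with $X=e^{s/(w+1)}$, gives a non-zero integer polynomial
$P\in E_d$ with $N_{\xi,s,0}(P)\ll X$. Hence
$\psi_d(\bR P;\xi,s,0)\ge s/d-s/(w+1)-\cO(1)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmA}]
The exponents are invariant under integer translations, so we work in $[0,1]$.
Fix $\gamma\in(0,1]$ and an integer $B\ge1$ with $(4/5)^B\le\gamma$. Suppose
that $\hw_{d-1}(\xi)>d-1$ for all $d$ in an infinite set $\cD$, and let
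$\epsilon_d$ be as in the lemma. For $i=1,\dots,B$ in turn, put
\[
 \delta_i=\frac{\gamma}{B(1+q_1+\cdots+q_{i-1})},
\]
choose $\cF_i\subset\cD$ by Theorem \ref{thmD} applied to $\gamma$ and
$\delta_i$, and choose an integer $q_i\ge1/\delta_i$ with
$q_i\ge2d^3/\epsilon_d$ for all $d\in\cF_i$.

The sets $\cF_i$, the integers $q_i$ and the numbers $\epsilon_d$ with
$d\in\bigcup\cF_i$ depend on $\xi$, but there are only countably many
possibilities for them. So we may fix them. Discard the $B$ sets of dimension
at most $\gamma$ given by Theorem \ref{thmD}. For each remaining $\xi$ there
is an integer $R_0$ such that, for every integer $R\ge R_0$ and every $i$,
some $d\in\cF_i$ satisfies $\Psi_d^-(\xi,R)\ge\epsilon_d$ and
$\Psi_d^+(\xi,R)\le\delta_i$. Fix $R_0$ as well, and let $\cE$ be the
resulting set of numbers. Since $\gamma$ is arbitrary, it suffices to show
that $\dim_H\cE\le2\gamma$.

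Let $R$ be a large integer. Intersecting the decompositions given by Theorem
\ref{thmC}, we write $\cE$ as a union of $R^{\cO(1)}$ sets $Y$. Each of them
comes with sets $G_1,\dots,G_B$, where $G_i$ is a union of $q_i$ intervals on
which $Y$ is $\cO(1)$-thin, and $|G_i\cap I|\ge|I|/5-\delta_iR$ for all
intervals $I\subset[R,2R]$. The complement of $G_1\cup\dots\cup G_i$ in
$[R,2R]$ consists of at most $1+q_1+\cdots+q_i$ intervals. Its measure $m_i$
therefore satisfies $m_0=R$ and
\[
 m_i\le\tfrac45m_{i-1}+\gamma R/B \qquad(1\le i\le B),
\]
and so $m_B\le2\gamma R$.

Cut $[R,2R]$ into $\cO(1)$ pieces at the endpoints of all these intervals. If
$[s,s']$ is a piece, a covering of $Y$ by intervals of length $e^{-s}$ yields
a covering by intervals of length $e^{-s'}$. The number of intervals is
multiplied by $\cO(1)$ if the piece lies in some $G_i$, and by $\cO(e^{s'-s})$
otherwise. Thus the least number $\nu(R)$ of intervals of length $e^{-R}$
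needed to cover $\cE$ satisfies
\[
 \nu(2R)\le R^{\cO(1)}e^{2\gamma R}\nu(R).
\]
Letting $R$ run through the powers of $2$, we get
$\log\nu(R)\le2\gamma R+\cO((\log R)^2)$, and $\dim_H\cE\le2\gamma$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}
 \label{sec:B}

We may again assume that $\xi\in[0,1]$. In view of Theorem \ref{thmA}, it is
enough to establish the following lemma. It is essentially contained in
\cite{DS} and \cite{BT}, and we recall the argument.

\begin{lemma}
Let $\xi\in[0,1]$ be transcendental with $\hw_n(\xi)=n$. Then, for each
$\epsilon>0$, the inequality \eqref{eq:W} has infinitely many solutions of
each of the two kinds described in Theorem \ref{thmB}.
\end{lemma}

\begin{proof}
Put $d=n+1$ and $N=N_{\xi,a,0}$. By hypothesis, along some sequence
$a\to\infty$, the first minimum of $\Lambda=E_d\cap\bZ[T]$ for $N$ is at least
$e^{a/d-o(a)}$. By Minkowski's second theorem, $\Lambda$ then has a basis
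whose elements have norm at most $X=e^{a/d+o(a)}$. So every point of $E_d$
lies within $2dX$ of any given coset of $4\Lambda$. Choose in this way
$Q_1\in T^n+2+4\Lambda$ close to $4dX(T-\xi)$, and $Q_2\in2+4\Lambda$ close to
$4dX(T-\xi)-\xi^d$.

Both $Q=Q_1$ and $Q=T^d+Q_2$ are irreducible over the rationals, by
Eisenstein's criterion. They satisfy $|Q(\xi)|\ll Xe^{-a}$, $Q'(\xi)\ge X$ and
$\|Q\|\ll X$. Hence each has a real root $\alpha$ with
$0<|\xi-\alpha|\ll e^{-a}$ and $H(\alpha)\ll X$. The conclusion follows as
$a\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thmC}}
 \label{sec:C}

Fix $d\ge2$ and write $\varphi(W;\xi,s,b)=\psi_d(W;\xi,s+b,b)$. We first
examine how this quantity changes when $s$ decreases.

\begin{lemma}
 \label{C:lemma1}
To each rational subspace $W$ of $E_d$, other than $0$ and $E_d$, one can
attach a set $Z(W)$ of $\cO(1)$ complex numbers so that the following holds
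for all $\xi\in[0,1]$ and $s,b,\sigma\ge0$.
\begin{itemize}
\item[(i)] There is $b'\in[b,b+\sigma]$ with
$\varphi(W;\xi,s,b')\ge\varphi(W;\xi,s+\sigma,b)-2\sigma$.
\item[(ii)] If $|\xi-z|\ge e^{-s}$ for all $z\in Z(W)$, there is
$b'\in[b,b+\sigma]$ with
\[
 \varphi(W;\xi,s,b')\ge\varphi(W;\xi,s+\sigma,b)+\sigma/2-\cO(1).
\]
\end{itemize}
The implied constants depend only on $d$.
\end{lemma}

\begin{proof}
Put $\kappa=\dim(W)/d$ and $a=s+\sigma+b$. If $\kappa\le1/2$, take $b'=b$.
Then $a$ decreases by $\sigma$ and $D(W)$ does not increase, so $\varphi$
loses at most $\sigma/(1-\kappa)$. If $\kappa>1/2$, take $b'=b+\sigma$. Then
$a$ is unchanged and $\log D(W)$ gains at most $\sigma$, so $\varphi$ loses at
most $\sigma/\kappa$. This proves (i).

Let $p_I(\xi)$ be the Pl\"ucker coordinates of a basis of $W\cap\bZ[T]$ with
respect to the basis $((T-\xi)^i)_{0\le i<d}$. They are polynomials in $\xi$
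of degree at most $d^2$. Let $Z(W)$ consist of the roots of those which are
not identically zero. Divide the $p_I$ into four groups according to
$I\cap\{0,1\}$, and let $\pi_\emptyset,\pi_0,\pi_1,\pi_{01}$ be the Euclidean
norms of the groups at $\xi$. Then
\[
 D(W)^2=\pi_\emptyset^2+e^{2a}\pi_0^2+e^{2b}\pi_1^2+e^{2a+2b}\pi_{01}^2 .
\]
The Pl\"ucker relations which exchange the index $0$ give
$\pi_\emptyset\pi_{01}\ll\pi_0\pi_1$. If $I\cap\{0,1\}=\{0\}$, the derivative
$p_I'$ is the sum of $p_{(I\setminus\{0\})\cup\{1\}}$ and of a fixed linear
combination of coordinates from the group of $p_I$. Under the hypothesis of
(ii) we have $|p_I'(\xi)|\ll e^s|p_I(\xi)|$, and therefore
$\pi_1\ll e^s\pi_0$.

Consequently, whenever $a-b\ge s$, the covolume $D(W)$ is comparable to the
largest of
\[
 D_1=\pi_\emptyset,\qquad D_2=e^a\pi_0,\qquad D_3=e^{a+b}\pi_{01}.
\]
At the starting point $a=s+\sigma+b$, we also have
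$D_1D_3\ll e^{-\sigma}D_2^2$. So one of $D_1$ and $D_3$ is
$\ll e^{-\sigma/2}D(W)$.

If this is so for $D_3$, take $b'=b+3\sigma/4$. The three terms are multiplied
by $1$, $e^{-\sigma/4}$ and $e^{\sigma/2}$. Thus $\log D(W)$ gains at most
$\cO(1)$, while $a+b$ gains $\sigma/2$. If it is so for $D_1$, take
$b'=b+\sigma/4$. The terms are multiplied by $1$, $e^{-3\sigma/4}$ and
$e^{-\sigma/2}$. Thus $\log D(W)$ loses at least $\sigma/2-\cO(1)$, while
$a+b$ loses $\sigma/2$. Up to $\cO(1)$, the numerator of $\varphi$ gains at
least $\kappa\sigma/2$ in the first case and $(1-\kappa)\sigma/2$ in the
second. This proves (ii).
\end{proof}

From now on, $\epsilon,\delta,q$ are as in the theorem, $R$ is large,
$\ell=R/q$, and $\Psi(\xi,s)$ stands for $\Psi_d(\xi,R,s)$.

\begin{lemma}
 \label{C:lemma2}
Let $R\le s\le2R-\ell$, and let $J\subset[0,1]$ be an interval of length at
most $e^{-s}$ containing a point $\xi_0$ with $\Psi(\xi_0,s)\ge\epsilon R$.
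There is a set $Z$ of $\cO(1)$ complex numbers such that, for each $\xi\in J$,
\begin{equation}
 \label{eq:step}
 \Psi(\xi,s+\ell)\le\Psi(\xi,s)+\tfrac52\sigma-\tfrac12\ell+\cO(1),
\end{equation}
where $\sigma$ is the point of $[0,\ell]$ nearest to
$-s-\log\operatorname{dist}(\xi,Z)$, and $\sigma=0$ if $Z$ is empty.
\end{lemma}

\begin{proof}
Put $\Psi_0=\Psi(\xi_0,s)$. Let $\cW$ be the set of all $W$ such that
$\varphi(W;\xi_0,s,b)\ge\Psi_0-3\ell$ for some $b\in[0,2R-s]$. As $\varphi$ is
$4d$-Lipschitz in $b$, each $W\in\cW$ satisfies
$\varphi(W;\xi_0,s,b)\ge\Psi_0-6d\ell$ for some multiple $b$ of $\ell$ in this
range.

Suppose that two distinct subspaces $W,W'$ of the same dimension $\kappa d$ do
so for the same $b$. Their sum and intersection have dimensions $\kappa d+j$
and $\kappa d-j$ with $j\ge1$. Every rational subspace $W''$ of dimension
$\kappa''d$, including $0$ and $E_d$, satisfies
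\[
 \kappa''(s+2b)-\log D(W'')\le\kappa''(1-\kappa'')\Psi_0 .
\]
So \eqref{eq:sub} yields
\[
 2\kappa(1-\kappa)(\Psi_0-6d\ell)\le
 \big(2\kappa(1-\kappa)-2j^2/d^2\big)\Psi_0 .
\]
This gives $2\Psi_0\le3d^3\ell\le\frac32\epsilon R$, a contradiction. Hence
$\cW$ has at most $d(q+1)$ elements. We take for $Z$ the union of the sets
$Z(W)$ with $W\in\cW$.

Let $\xi\in J$. For $0\le b\le2R-s$ we have $b\le s$, and Taylor's formula
shows that $N_{\xi,s+b,b}\asymp N_{\xi_0,s+b,b}$. Thus
$\varphi(W;\xi,s,b)=\varphi(W;\xi_0,s,b)+\cO(1)$ for all $W$, and
$\Psi(\xi,s)=\Psi_0+\cO(1)$.

Now choose $W$ and $b$ which realize $\Psi(\xi,s+\ell)$. The changes of
parameters in Lemma \ref{C:lemma1} never increase $a$, so they preserve the
constraint $a\le2R$. If $W\notin\cW$, part (i) gives
$\Psi(\xi,s+\ell)-2\ell\le\Psi_0-3\ell+\cO(1)$, which implies \eqref{eq:step}.
If $W\in\cW$, we go from $s+\ell$ down to $s+\sigma$ by part (ii), omitting
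this step when $\sigma=\ell$, and then down to $s$ by part (i). We get
\[
 \Psi(\xi,s)\ge\Psi(\xi,s+\ell)+(\ell-\sigma)/2-2\sigma-\cO(1),
\]
which is \eqref{eq:step}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmC}]
For $0\le i<q$, put $s_i=R+i\ell$ and partition $[0,1]$ into intervals of
length between $e^{-s_i}/2$ and $e^{-s_i}$. Apply Lemma \ref{C:lemma2} to
those which meet the set under study. This attaches to each point $\xi$ of
that set numbers $\sigma_i(\xi)\in[0,\ell]$. Divide the set into at most
$(R+1)^q$ parts $Y$ according to the integers
$x_i=\lfloor\sigma_i(\xi)\rfloor$.

If $x_i>0$, each point of $Y$ lies within $e^{-s_i-x_i}$ of the set $Z$
attached to its interval. So $Y$ is $\cO(1)$-thin on $[s_i,s_i+x_i]$, and this
is trivially true if $x_i=0$. Let $G$ be the union of these $q$ intervals.

Given an interval $I\subset[R,2R]$, add the inequalities \eqref{eq:step} over
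all $i$ with $[s_i,s_i+\ell]\subset I$. As $0\le\Psi\le\delta R$, we obtain
\[
 \tfrac52|G\cap I|\ge\tfrac12(|I|-2\ell)-\delta R-\cO(1).
\]
Since $\ell\le\delta R$, this gives $|G\cap I|\ge|I|/5-\delta R$ for large
$R$.
\end{proof}

\section{Proof of Theorem \ref{thmD}}
 \label{sec:D}

Fix $\gamma,\delta\in(0,1]$ and put
\[
 C=2/\gamma,\qquad \beta=\delta^2/(4000C) \et \rho=\beta^2/(16C).
\]
We use the following theorem of Bernik \cite{Be}. For $w\ge n$, the real
numbers $\xi$ such that $|Q(\xi)|<\|Q\|^{-w}$ for infinitely many
$Q\in\bZ[T]$ of degree at most $n$ form a set of dimension $(n+1)/(w+1)$. For
$w=Cn$, this dimension is at most $\gamma$. We discard these sets for all
$n\ge1$, together with the algebraic numbers. Once the finitely many degrees
to be used are chosen, what remains of $[0,1]$ is a countable union of sets
$X$ on each of which
\begin{equation}
 \label{eq:tame}
 |Q(\xi)|\gg\|Q\|^{-C\deg Q}
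\end{equation}
holds uniformly for $\xi\in X$ and for all non-zero $Q\in\bZ[T]$ of those
degrees. It suffices to treat one such $X$, provided that the choice of $\cF$
does not depend on it.

Let $\cT(R)$ be the triangle defined by $b\ge0$, $a-b\ge R$ and $a\le2R$. In
Lemmas \ref{D:facts} to \ref{D:trans}, we assume that $\xi\in X$, that
$(a,b)\in\cT(R)$, that $d$ and $m$ are large in terms of $\gamma$ and $\delta$
alone, and that $R$ is an integer, large in terms of all fixed data including
$X$. We put $u=a+b$, so that $R\le u\le3R$. We denote by $t_1\le\dots\le t_d$
the logarithms of the successive minima of $E_d\cap\bZ[T]$ for $N$. By
Minkowski's second theorem, their sum is $u+\cO(1)$, and
$\log D(W)\ge t_1+\dots+t_k-\cO(1)$ if $\dim W=k$. We also have
$t_1\ge-\cO(1)$. Gelfond's estimate $\|PQ\|\asymp\|P\|\,\|Q\|$ is used freely.

\begin{lemma}
 \label{D:facts}
Let $W$ be a rational subspace of dimension $k\ge1$.
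\begin{itemize}
\item[(i)] We have $\dim(W+TW)\ge k+1$. If equality holds, then $W=SE_k$ for a
primitive $S\in\bZ[T]$.
\item[(ii)] If $S\in\bZ[T]$ is primitive, then $H(SE_k)\asymp\|S\|^k$.
\item[(iii)] If $Q\ne0$ and $Q,TQ\in W$, then
$D(W)\gg e^uH(W)Q(\xi)^2/\|Q\|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The inequality in (i) is clear from degrees. If it is an equality and $k\ge2$,
then $W'=\{P\in W:TP\in W\}$ has dimension $k-1$ and $W'+TW'=W$. We conclude
by induction on $k$.

For (ii), Gauss' lemma shows that $H(SE_k)$ is the norm of
$S\wedge\dots\wedge T^{k-1}S$. This is a continuous function of the real
polynomial $S$, homogeneous of degree $k$, which vanishes only at $0$.

For (iii), the ratio $D(W)/H(W)$ is the product of the singular values of the
identity map of $W$, from the standard norm to $N$. All of them are $\gg1$.
The product of the two largest is $\gg e^uQ(\xi)^2/\|Q\|^2$, because
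$Q\cdot(TQ)'-Q'\cdot TQ=Q^2$.
\end{proof}

\begin{lemma}
 \label{D:last}
We have $t_d\le700C^2R/d$.
\end{lemma}

\begin{proof}
Put $n=\lfloor d/4\rfloor\ge d/8$. For large $h$, the box principle gives a
non-zero $Q\in\bZ[T]$ of degree at most $n$ with $\|Q\|\le e^h$ and
$|Q(\xi)|\ll e^{-nh}$. Consider its non-constant irreducible factors, with
multiplicity. By \eqref{eq:tame}, those of height at most $e^{h/(2C)}$
contribute at most $nh/2+\cO(1)$ to $-\log|Q(\xi)|$. There are at most $3C$
others. So one factor $S$ satisfies
\[
 h/(2C)<\log\|S\|\le h+\cO(1) \et |S(\xi)|\le e^{-nh/(7C)} .
\]
Take $h=14CR/n$ and then $h=42C^2R/n$. We get irreducible polynomials
$S_1,S_2$ of different heights, hence coprime, with $|S_i(\xi)|\le e^{-2R}$.
Thus $N(S_i^2)\ll\|S_i\|^2$. As $\deg(S_1^2S_2^2)\le d$, the space $E_d$ is
spanned by the polynomials $T^jS_i^2$ which it contains. Therefore
$t_d\le84C^2R/n+\cO(1)$.
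\end{proof}

The next lemma replaces a subspace of small covolume by a single small
polynomial.

\begin{lemma}
 \label{D:poly}
If $\Psi_d^+(\xi,R)>\delta$, there are an integer point $(a,b)\in\cT(R)$, an
integer $m\in[d/2,d]$ and a primitive integer polynomial $P\in E_m$ with
\[
 \log N(P)\le(1-10\beta)u/m .
\]
\end{lemma}

\begin{proof}
Choose $W$ and $(a,b)\in\cT(R)$ with $\psi_d(W;\xi,a,b)>\delta R$, and replace
$a$ and $b$ by their integer parts. With $\kappa=\dim(W)/d$, we get
$\log D(W)\le\kappa u-\kappa(1-\kappa)\delta u/3+\cO(1)$. If $\kappa\le1/2$,
it follows that $t_1\le(1-\delta/6)u/d+\cO(1)$, and we take $m=d$. Otherwise,
it follows that $t_d\ge(1+\delta/6)u/d-\cO(1)$.

In the latter case, put $t=(1+\delta/7)u/d$, $\eta=\delta/(30C)$,
$h=\lfloor\eta d\rfloor$ and $m=d-h$. Fix $c\ge0$, depending only on $d$, with
$N(TP)\le e^cN(P)$ on $E_d$. For $m\le i\le d$, let $W_i$ be spanned by the
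integer polynomials $P\in E_i$ with $\log N(P)\le t+ci$, and let $q_i$ be its
codimension in $E_i$. Then $W_i+TW_i\subset W_{i+1}$ and $q_d\ge1$.

We claim that $q_m>h$. If not, Lemma \ref{D:facts}(i) gives
$h\ge q_m\ge\dots\ge q_d\ge1$. So $q_i=q_{i+1}$ for some $i$, and $W_i=SE_k$
with $S$ primitive, $\deg S\le h$ and $k\ge d-2h$. Parts (ii) and (iii) of the
same lemma, with \eqref{eq:tame}, give
\[
 D(W_i)\gg e^u\|S\|^{k-2-2Ch}\ge e^u .
\]
But Minkowski's theorem in $E_i$ gives $D(W_i)\ll e^{u-q_it}\le e^{u-t}$. This
contradiction proves the claim.

Thus more than $\eta d$ of the $m$ logarithmic minima of $E_m$ exceed $t$, and
$t\ge(1+\delta/10)u/m$. Since their sum is $u+\cO(1)$, the first of them is at
most $(1-\eta\delta/10)u/m+\cO(1)$. It remains to note that
$\eta\delta/10>10\beta$.
\end{proof}

We now show that the small polynomials attached to two distant points span
very different subspaces.

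\begin{lemma}
 \label{D:far}
Let $Q\in E_m$ be a non-zero integer polynomial with $\log\|Q\|\le3R/m$ and
with no complex root within $e^{-\rho R}$ of $\xi$. Then
$|Q(\xi)|\ge e^{-\beta R}$.
\end{lemma}

\begin{proof}
Let $S$ be an irreducible factor of $Q$, of degree $n\ge1$ and height $e^h$.
Order its roots $\alpha_j$ so that the numbers
$v_j=\max\{0,-\log|\xi-\alpha_j|\}$ decrease, and put $v=\sum v_j$. Then
$e^{-v}\le|S(\xi)|\ll e^{h-v}$, so \eqref{eq:tame} gives
$v\le(C+1)nh+\cO(1)$. For $i<j$ we have
\[
 |\alpha_i-\alpha_j|\ll e^{-v_j}\max\{1,|\alpha_i|\}\max\{1,|\alpha_j|\}.
\]
As the discriminant of $S$ is a non-zero integer, this implies
$\sum(j-1)v_j\le nh+\cO(1)$. Since $v_j\le\rho R$ for all $j$, we get
\[
 v^2\le\rho R\sum_j(2j-1)v_j\le\rho R\,(4Cnh+\cO(1)).
\]
By the Cauchy--Schwarz inequality, the sum of $\sqrt{nh}$ over the factors of
$Q$, with multiplicity, is at most $\sqrt{3R+\cO(1)}$. Hence
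$-\log|Q(\xi)|\le\sqrt{12C\rho}\,R+\cO(\sqrt R)\le\beta R$.
\end{proof}

To the integer $m$ we attach
\begin{equation}
 \label{eq:rfg}
 r=\lfloor\beta m\rfloor,\qquad f=\lfloor\rho m\rfloor \et g=m+r .
\end{equation}

\begin{lemma}
 \label{D:trans}
Let $Q$ be as in Lemma \ref{D:far} and primitive. If $W\subset E_g$ is spanned
by integer polynomials $P$ with $\log N(P)\le(1-8\beta)u/m$, then
$W\cap QE_f=0$.
\end{lemma}

\begin{proof}
Suppose the contrary. For $0\le i\le2r$, put
\[
 W_i=W+TW+\dots+T^iW \et A_i=\{S\in E_{f+i}: QS\in W_i\}.
\]
We have $A_0\ne0$ and $A_i+TA_i\subset A_{i+1}$. So the codimension of $A_i$
in $E_{f+i}$ is less than $f$ and does not increase with $i$. As $f\le r$, it
takes the same value at $i$ and $i+1$ for some $i\in[r,2r)$. By Lemma
\ref{D:facts}(i), we then have $A_i=SE_k$ with $S$ primitive, $\deg S<f$ and
$k>r$.

Since $\dim W_i\le(1+3\beta)m$, we have
$H(W_i)\ll D(W_i)\ll e^{(1-5\beta)u}$. Moreover $QSE_k=W_i\cap QE_{f+i}$ and
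$f+i\le m$. So \eqref{eq:sub} and Lemma \ref{D:facts}(ii) give
\[
 \|QS\|^k\ll H(W_i)\|Q\|^{f+i}\ll e^{6R}.
\]
Thus $\log\|QS\|$ and $\log\|S\|$ are at most $6R/r+\cO(1)$. Lemma
\ref{D:facts}(iii), applied to $QS$ and $W_i$, gives
$|Q(\xi)S(\xi)|\ll e^{-5\beta u/2}\|QS\|$. By Lemma \ref{D:far}, it follows
that
\[
 -\log|S(\xi)|\ge\tfrac32\beta R-6R/r-\cO(1)\ge\beta R .
\]
On the other hand, we have $f/r\le2\rho/\beta$, and so \eqref{eq:tame} gives
\[
 -\log|S(\xi)|\le6CfR/r+\cO(1)\le\tfrac34\beta R+\cO(1).
\]
This is a contradiction.
\end{proof}

A large family of very different subspaces cannot lie in a variety of small
dimension.

\begin{lemma}
 \label{D:modp}
Let $W_1,\dots,W_M$ be rational subspaces of $E_g$ of dimension $k$, with
$H(W_i)\le e^{3R}$ and $\dim(W_i+W_j)\ge k+f$ for $i\ne j$. Suppose that they
lie in an irreducible variety $Y\subset E_g\otimes\bC$ of degree $\cO(1)$ and
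of dimension at most $k+h$, where $h$ is an integer with $0\le h<f/2$. Then,
for large $R$, we have $M\ll e^{12hR/f}$.
\end{lemma}

\begin{proof}
Identify $E_g\cap\bZ[T]$ with $\bZ^g$, and choose a prime $p$ with
$e^{12R/f}<p\le2e^{12R/f}$. Let $\overline W_i\subset\bF_p^g$ be the reduction
of $\Lambda_i=W_i\cap\bZ^g$. It has dimension $k$. By \eqref{eq:sub}, the
index of $\Lambda_i+\Lambda_j$ in $(W_i+W_j)\cap\bZ^g$ is at most
$e^{6R}<p^{f/2}$. So, for $i\ne j$, the sum $\overline W_i+\overline W_j$ has
dimension at least $k+f/2$, and $\overline W_i\cap\overline W_j$ has at most
$p^{k-f/2}$ elements. Putting $M'=\min\{M,\lfloor p^{f/2}\rfloor\}$, we
conclude that $\bigcup\overline W_i$ has at least $M'p^k/2$ elements.

For any $k+h+1$ of the coordinates, there is a non-zero polynomial in these
coordinates, of degree at most $\deg Y$, which vanishes on $Y\cap\bZ^g$. Its
coefficients solve a rational linear system, so we can take them to be coprime
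integers. The reductions of these polynomials define an algebraic set of
dimension at most $k+h$ and of bounded degree, which contains
$\bigcup\overline W_i$. Such a set has $\cO(p^{k+h})$ points over $\bF_p$
(Lemma 1 of \cite{LW}). Hence $M'\ll p^h$. As $h<f/2$, this forces $M'=M$, and
the lemma follows.
\end{proof}

We come to the zero estimate. Let $g_1,\dots,g_K$ be positive integers, and
put
\[
 U_j=\operatorname{Sym}^{g_j}(\bC^{g_j}) \et U=U_1\otimes\dots\otimes U_K .
\]
Note that $\dim U_j\le4^{g_j}$. Let $\cM$ be the set of families
$\mu=(\mu_{j,i})$ of non-negative integers, indexed by $1\le j\le K$ and
$1\le i\le g_j$, with $\sum_i\mu_{j,i}=g_j$ for each $j$. Given vectors
$w_{j,i}$ with $g_j$ coordinates, we write
$w^\mu=\bigotimes_j\prod_iw_{j,i}^{\mu_{j,i}}$, the products being taken in
the symmetric algebras.

If $\mu$ is chosen uniformly at random in $\cM$, its $K$ blocks are
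independent. Each $\mu_{j,i}$ has mean $1$ and variance
$2(g_j-1)/(g_j+1)<2$. Two distinct entries of one block have non-positive
covariance, by symmetry, since the sum of the block is constant.

\begin{proposition}
 \label{D:zero}
Let $A,\theta>0$, and suppose that, for each $j$,
\begin{equation}
 \label{eq:growth}
 g_j\ge16KA^2\theta^{-4} \et g_j\ge4A\theta^{-2}\sum_{i<j}4^{g_i}.
\end{equation}
Let $\bK$ be a finitely generated field extension of $\bC$. For each $j$, let
$(w_{j,i})_i$ be a basis of $\bK^{g_j}$, let
$0\le\omega_{j,1}\le\dots\le\omega_{j,g_j}\le A/g_j$ be real numbers, and let
$k_j\ge1$ and $l_j\ge\theta g_j$ be integers. Assume that
\begin{itemize}
\item[(a)] $\omega_{j,i}\ge\omega_{j,k_j}+\theta/g_j$ for all $i>k_j+l_j$;
\item[(b)] the coordinates of $w_{j,k_j}$ generate a field of transcendence
degree at least $k_j+2l_j$ over $\bC$.
\end{itemize}
Call $\mu\in\cM$ \emph{good} if
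\begin{equation}
 \label{eq:good}
 \sum_{j,i}\mu_{j,i}\omega_{j,i}\le\sum_{j,i}\omega_{j,i}-K\theta^2/4 .
\end{equation}
If $\Sigma$ is a complex subspace of $U$ such that $\Sigma\otimes\bK$ contains
$w^\mu$ for every good $\mu$, then $\dim\Sigma\ge\frac12\dim U$.
\end{proposition}

\begin{proof}
Let $F_j(x)\subset U_j\otimes\bK$ be spanned by the monomials
$\prod_iw_{j,i}^{\mu_i}$ with $\sum_i\mu_i\omega_{j,i}\le x$. For given
weights, it depends only on the complete flag defined by the basis
$(w_{j,i})_i$. The derivations $\partial$ of $\bK$ over $\bC$ act on all our
spaces through the coordinates. They preserve $\Sigma\otimes\bK$, and
Leibniz' rule gives
\begin{equation}
 \label{eq:der}
 \partial F_j(x)\subset F_j(x+A/g_j).
\end{equation}
For a $\bK$-subspace $F$ of $U_j\otimes\bK$, let $F'$ be spanned by $F$ and
all the $\partial F$. After $4^{g_j}$ repetitions of this operation, we reach
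the smallest subspace containing $F$ which is stable under all derivations.
Put $\Omega_j=\sum_i\omega_{j,i}$, and let $G_j$ be the subspace so obtained
from $F_j(\Omega_j-\theta^2/2)$.

We first show, by induction on $j=0,\dots,K$, that $\Sigma\otimes\bK$ contains
\begin{equation}
 \label{eq:ind}
 G_1\otimes\dots\otimes G_j\otimes
 \bigotimes_{i>j}F_i\big(\Omega_i-\theta^2/4-s_jA/g_i\big),
 \quad\text{where } s_j=\sum_{i\le j}4^{g_i}.
\end{equation}
For $j=0$ this follows from the hypothesis. Let $j\ge1$, and put
$G=G_1\otimes\dots\otimes G_{j-1}$. If $\Sigma\otimes\bK$ contains a space
$G\otimes F\otimes\bigotimes_{i>j}F_i(x_i)$, then, by \eqref{eq:der} and
Leibniz' rule, it contains
\[
 G\otimes F'\otimes\bigotimes_{i>j}F_i(x_i-A/g_i).
\]
Since $s_{j-1}A/g_j\le\theta^2/4$, the induction hypothesis allows us to start
with $F=F_j(\Omega_j-\theta^2/2)$. Repeating the step $4^{g_j}$ times gives
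\eqref{eq:ind}. In particular, $\dim\Sigma\ge\prod_j\dim_\bK G_j$.

It remains to prove that $\dim_\bK G_j\ge(1-1/(2K))\dim U_j$. We fix $j$, drop
it from the notation, and put $v=w_k$. By (b), the vectors $\partial v$ form a
$\bK$-subspace of dimension at least $k+2l$. Hence there is a set $J$ of at
least $l$ indices $i>k+l$ for which some derivation $\partial_i$ satisfies
\[
 \partial_iv\in\langle w_1,\dots,w_i\rangle\setminus
               \langle w_1,\dots,w_{i-1}\rangle .
\]
Replacing $w_i$ by $\partial_iv$ for $i\in J$ changes neither $v$ nor the
flag. So we may assume that $\partial_iv=w_i$ for $i\in J$.

Given an exponent $\mu=(\mu_1,\dots,\mu_g)$ of sum $g$, replace by $v$ each
factor $w_i$ with $i\in J$ in the monomial $\prod w_i^{\mu_i}$. Then apply
$\partial_i$ exactly $\mu_i$ times for each $i\in J$, in any order. The result
$y_\mu$ is congruent, modulo $v^{\mu_k+1}$, to a positive integer multiple of
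$\prod w_i^{\mu_i}$. Looking at the smallest value of $\mu_k$ in a linear
relation, we see that the $y_\mu$ are linearly independent.

Put $\omega_i'=\omega_k$ for $i\in J$ and $\omega_i'=\omega_i$ otherwise. Then
$y_\mu\in G_j$ as soon as $\sum\mu_i\omega_i'\le\Omega-\theta^2/2$. For random
$\mu$, this sum has mean $\sum\omega_i'\le\Omega-\theta^2$ by (a), and
variance at most $2A^2/g$. By Chebyshev's inequality, the condition fails with
probability at most $8A^2/(\theta^4g)\le1/(2K)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmD}]
Put
\[
 A=701C^2,\quad \sigma=\frac{\gamma\rho}3,\quad
 L=\Big\lceil\frac{100}{\sigma\rho}\Big\rceil,\quad
 \theta=\frac\beta{2L} \et \epsilon=\frac{\theta^2}{10}.
\]
Choose $K$ so large that the integer $i_0=\lceil4K/\sigma\rceil$ satisfies
\begin{equation}
 \label{eq:K}
 8i_0\exp(-\epsilon^2K/54)<\epsilon .
\end{equation}
Then choose $\cF=\{d_1,\dots,d_K\}\subset\cD$, with $d_1$ large and with each
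$d_j$ so large in terms of the preceding ones that \eqref{eq:growth} holds
whenever $d_j/2\le g_j\le2d_j$ for all $j$. This choice does not depend on
$X$.

We claim that, for large $R$, a set $\Xi$ of points of $X$ which satisfy
\eqref{eq:large} and are at mutual distances at least $e^{-\rho R}$ has at
most $e^{\gamma\rho R}$ elements. If so, the points of $X$ satisfying
\eqref{eq:large} are covered by $e^{\gamma\rho R}$ intervals of length
$2e^{-\rho R}$. As $\sum_Re^{(\gamma-\gamma')\rho R}$ converges for each
$\gamma'>\gamma$, the theorem follows. Suppose therefore that $R$ is large and
that $\#\Xi>e^{\gamma\rho R}=e^{3\sigma R}$.

\medskip
\emph{Step 1: choice of subspaces.}
Fix $\xi\in\Xi$ and $j$. Lemma \ref{D:poly}, with $d=d_j$, provides $a,b,m$
and $P$. Define $f$ and $g$ by \eqref{eq:rfg}, and put $l=\lceil g/L\rceil$.
Let $t_1,\dots,t_g$ be the logarithmic minima of $E_g$, realized by linearly
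independent integer polynomials $w_1,\dots,w_g$. Put
$\omega_i=\lceil\max\{t_i,0\}\rceil/R$. Then
\begin{equation}
 \label{eq:omega}
 N(w_i)\le e^{R\omega_i},\qquad R\sum_i\omega_i=u+\cO(1),\qquad
 0\le\omega_i\le A/g,
\end{equation}
where the last bound comes from Lemma \ref{D:last}.

Consider the numbers $x_h=(1-9\beta+h\beta/L)u/m$ for $0\le h\le L$. One of
the $L$ intervals $(x_h,x_{h+1}]$ contains $t_i$ for at most $l$ indices $i$.
Let $k$ be the number of indices $i$ with $t_i\le x_h$, and let
$W=\langle w_1,\dots,w_k\rangle$. Since $x_{h+1}-x_h\ge2\theta R/g$, we have
\begin{equation}
 \label{eq:gap}
 \omega_i\ge\omega_k+\theta/g \quad\text{for } i>k+l .
\end{equation}
The space $W$ contains every integer polynomial of $E_g$ of norm at most
$e^{x_0}$, and so it contains $PE_f$. It satisfies the hypothesis of Lemma
\ref{D:trans}, and $H(W)\le e^{3R}$. Note also that $\log\|P\|\le3R/m$.

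We now restore the index $j$. There are only $R^{\cO(1)}$ possibilities for
the numbers $a_j,b_j,m_j,k_j$ and $\omega_{j,i}$. Passing to a subset of $\Xi$
with at least $e^{2\sigma R}R^{-\cO(1)}$ elements, we may assume that they do
not depend on $\xi$, and that $\Xi$ lies within $e^{-\sigma R}$ of a point
$\xi_0\in[0,1]$.

For each $\xi'\in\Xi$, only $\cO(1)$ points $\xi\in\Xi$ are within
$e^{-\rho R}$ of a root of some $P_j(\xi')$. A graph of bounded average degree
has an independent set of positive proportion. So, keeping a fixed proportion
of $\Xi$, we may assume that this never happens with $\xi\ne\xi'$. Lemma
\ref{D:trans} then gives $W_j(\xi)\cap P_j(\xi')E_{f_j}=0$, whence
\begin{equation}
 \label{eq:apart}
 \dim\big(W_j(\xi)+W_j(\xi')\big)\ge k_j+f_j
 \qquad(\xi\ne\xi',\ 1\le j\le K).
\end{equation}

\medskip
\emph{Step 2: the good monomials span a large space.}
Identify $E_{g_j}\otimes\bC$ with $\bC^{g_j}$ through the coefficients, and
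define good exponents by \eqref{eq:good}. Let $\Sigma\subset U$ be spanned by
the tensors $w(\xi)^\mu$ with $\xi\in\Xi$ and $\mu$ good. We show that
$\dim\Sigma\ge\frac12\#\cM$.

Consider the algebraic set of all families $w=(w_{j,i})$ of complex vectors
such that $w^\mu\in\Sigma$ for each good $\mu$. It is defined by equations of
degree $g_1+\dots+g_K$. By B\'ezout's inequality, it has $\cO(1)$ irreducible
components, each of degree $\cO(1)$. Given $\xi\in\Xi$, replace each
$w_{j,k_j}(\xi)$ by an arbitrary vector of $W_j(\xi)\otimes\bC$. Since the
weights increase with $i$, the resulting families all belong to the algebraic
set. They form an affine space, which lies in a single component. Some
component $Z$ arises in this way for at least $e^{\sigma R}$ points $\xi$.

Let $Y_j$ be the Zariski closure of the image of $Z$ under the projection
$w\mapsto w_{j,k_j}$. It has degree $\cO(1)$ and contains $W_j(\xi)$ for these
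points $\xi$. As $l_j\le2g_j/L$ and $f_j\ge\rho g_j/2$, we have
\[
 24l_j/f_j\le96/(L\rho)<\sigma<1 .
\]
By \eqref{eq:apart} and Lemma \ref{D:modp} with $h=2l_j$, we must have
$\dim Y_j>k_j+2l_j$. The generic point of $Z$ is a family of bases over
$\bK=\bC(Z)$, because $Z$ contains such a family. In view of \eqref{eq:omega}
and \eqref{eq:gap}, Proposition \ref{D:zero} applies to it and gives
$\dim\Sigma\ge\frac12\dim U=\frac12\#\cM$.

\medskip
\emph{Step 3: the auxiliary form.}
Put $u=\sum_j(a_j+b_j)\le3KR$, and for $\nu\in\cM$ put
\[
 \lambda(\nu)=\sum_j(a_j\nu_{j,1}+b_j\nu_{j,2}).
\]
Call $\nu$ \emph{light} if $\lambda(\nu)<u-\epsilon KR$. For random $\nu$, the
$K$ terms of this sum are independent and non-negative. Their second moments
are at most $27R^2$, and their means add up to $u$. The inequality
$e^{-x}\le1-x+x^2/2$ for $x\ge0$ shows that the mean of $e^{-y\lambda(\nu)}$
is at most $\exp(-yu+27KR^2y^2/2)$ for each $y>0$. Taking $y=\epsilon/(27R)$,
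we find that the proportion of light exponents is at most
$\tau=\exp(-\epsilon^2K/54)$.

By Step 2, we can select at least $\frac12\#\cM$ of the coordinate functions
on $U$, relative to its monomial basis, whose restrictions to $\Sigma$ are
linearly independent. Let $\Phi$ be an integer linear combination of them. Put
$z_{j,i}(x)=(T-x)^{i-1}\in E_{g_j}$ and $\Phi_\nu(x)=\Phi(z(x)^\nu)$. Each
$\Phi_\nu$ is a polynomial in $x$ of bounded degree, whose coefficients are
fixed linear forms in those of $\Phi$. We require that
\begin{equation}
 \label{eq:aux}
 |\Phi_\nu^{(i)}(\xi_0)|\le e^{-3KR}
 \quad\text{for all light $\nu$ and } 0\le i<i_0 .
\end{equation}
There are at least $\exp(\epsilon KR\,\#\cM/2)$ forms $\Phi$ with coefficients
in $[0,e^{\epsilon KR}]$. The corresponding vectors of derivatives occurring
in \eqref{eq:aux} fall into $\ll\exp(4KRi_0\tau\,\#\cM)$ cubes of side
$e^{-3KR}$. By \eqref{eq:K}, two of them fall into the same cube. Taking their
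difference, we obtain a form $\Phi$ which satisfies \eqref{eq:aux}, has
coefficients at most $e^{\epsilon KR}$ in absolute value, and does not vanish
identically on $\Sigma$.

Let $\xi\in\Xi$. We have $|\Phi_\nu(\xi)|\ll e^{\epsilon KR}$ for every $\nu$.
If $\nu$ is light, Taylor's formula at $\xi_0$ gives
\[
 |\Phi_\nu(\xi)|\ll e^{-3KR}+e^{\epsilon KR-i_0\sigma R}\ll e^{-u}.
\]
Thus $e^{-\lambda(\nu)}|\Phi_\nu(\xi)|\ll e^{2\epsilon KR-u}$ for all
$\nu\in\cM$.

Let $\mu$ be good, and expand $w(\xi)^\mu$ in the basis
$(z(\xi)^\nu)_{\nu\in\cM}$. By the definition of $N$, together with
\eqref{eq:good} and \eqref{eq:omega}, the coefficient of $z(\xi)^\nu$ is
\[
 \ll\exp\Big(R\sum_{j,i}\mu_{j,i}\omega_{j,i}-\lambda(\nu)\Big)
 \ll\exp\big(u-KR\theta^2/4-\lambda(\nu)\big).
\]
Therefore
\[
 |\Phi(w(\xi)^\mu)|\ll\exp\big((2\epsilon-\theta^2/4)KR\big)
 =\exp(-KR\theta^2/20).
\]
The left hand side is an integer, so it is zero when $R$ is large. Hence
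$\Phi$ vanishes on $\Sigma$. This contradiction proves the claim and the
theorem.
\end{proof}

\begin{remark}
The argument plays infinitely many degrees against each other. It gives no
bound for $n_0(\xi)$, and it says nothing about the exceptions in one fixed
degree $n\ge3$. It also relies on the margin $\epsilon_d$ of Lemma
\ref{A:lemma}, and so it does not allow one to replace the factor
$H(\alpha)^\epsilon$ in \eqref{eq:W} by a constant.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BS}
D.~Badziahin, J.~Schleischitz,
An improved bound in Wirsing's problem,
{\it Trans.\ Amer.\ Math.\ Soc.\ }{\bf 374} (2021), 1847--1861.

\bibitem{Be}
V.~I.~Bernik,
Application of the Hausdorff dimension in the theory of Diophantine
approximations (in Russian),
{\it Acta Arith.\ }{\bf 42} (1983), 219--253.

\bibitem{BP}
E.~Bombieri, J.~Pila,
The number of integral points on arcs and ovals,
{\it Duke Math.\ J.\ }{\bf 59} (1989), 337--357.

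\bibitem{BL}
Y.~Bugeaud, M.~Laurent,
Exponents of Diophantine approximation and Sturmian continued fractions,
{\it Ann.\ Inst.\ Fourier} {\bf 55} (2005), 773--804.

\bibitem{BT}
Y.~Bugeaud, O.~Teuli\'e,
Approximation d'un nombre r\'eel par des nombres alg\'ebriques de degr\'e
donn\'e,
{\it Acta Arith.\ }{\bf 93} (2000), 77--86.

\bibitem{DSa}
H.~Davenport, W.~M.~Schmidt,
Approximation to real numbers by quadratic irrationals,
{\it Acta Arith.\ }{\bf 13} (1967), 169--176.

\bibitem{DS}
H.~Davenport, W.~M.~Schmidt,
Approximation to real numbers by algebraic integers,
{\it Acta Arith.\ }{\bf 15} (1969), 393--416.

\bibitem{EMM}
A.~Eskin, G.~Margulis, S.~Mozes,
Upper bounds and asymptotics in a quantitative version of the Oppenheim
conjecture,
{\it Ann.\ of Math.\ }{\bf 147} (1998), 93--141.

\bibitem{Gr}
D.~R.~Grayson,
Reduction theory using semistability,
{\it Comment.\ Math.\ Helv.\ }{\bf 59} (1984), 600--634.

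\bibitem{HB}
D.~R.~Heath-Brown,
The density of rational points on curves and surfaces,
{\it Ann.\ of Math.\ }{\bf 155} (2002), 553--595.

\bibitem{KKLM}
S.~Kadyrov, D.~Kleinbock, E.~Lindenstrauss, G.~A.~Margulis,
Singular systems of linear forms and non-escape of mass in the space of
lattices,
{\it J.\ Anal.\ Math.\ }{\bf 133} (2017), 253--277.

\bibitem{Kh}
O.~Khalil,
Bounded and divergent trajectories and expanding curves on homogeneous spaces,
arXiv:1806.06832.

\bibitem{LW}
S.~Lang, A.~Weil,
Number of points of varieties in finite fields,
{\it Amer.\ J.\ Math.\ }{\bf 76} (1954), 819--827.

\bibitem{Mo}
N.~Moshchevitin,
Approximation to a real number and its cube by rational numbers,
arXiv:2611.35899.

\bibitem{Pa}
A.~Po\"els,
On approximation to a real number by algebraic numbers of bounded degree,
arXiv:2405.08341.

\bibitem{Pb}
A.~Po\"els,
On uniform polynomial approximation,
arXiv:2405.07219.

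\bibitem{PR}
A.~Po\"els, D.~Roy,
Simultaneous rational approximation to successive powers of a real number,
arXiv:2109.14141.

\bibitem{Rt}
K.~F.~Roth,
Rational approximations to algebraic numbers,
{\it Mathematika} {\bf 2} (1955), 1--20.

\bibitem{Ra}
D.~Roy,
Approximation to real numbers by cubic algebraic integers I,
{\it Proc.\ London Math.\ Soc.\ }{\bf 88} (2004), 42--62.

\bibitem{Rb}
D.~Roy,
Approximation to real numbers by cubic algebraic integers II,
{\it Ann.\ of Math.\ }{\bf 158} (2003), 1081--1087.

\bibitem{Rc}
D.~Roy,
On the continued fraction expansion of a class of numbers,
arXiv:math/0409233.

\bibitem{Sh}
N.~A.~Shah,
Equidistribution of expanding translates of curves and Dirichlet's theorem on
Diophantine approximation,
{\it Invent.\ Math.\ }{\bf 177} (2009), 509--532.

\bibitem{Sp}
V.~G.~Sprind\v zuk,
{\it Mahler's problem in metric number theory},
Transl.\ Math.\ Monographs, vol.~25, Amer.\ Math.\ Soc., 1969.

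\bibitem{Wi}
E.~Wirsing,
Approximation mit algebraischen Zahlen beschr\"ankten Grades,
{\it J.\ Reine Angew.\ Math.\ }{\bf 206} (1961), 67--77.

\end{thebibliography}

\end{document}
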